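\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\bar H^{+}}
\newcommand{\Hm}{\bar H^{-}}
\newcommand{\dist}{\operatorname{dist}}

\title{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: one-handed Hamiltonians in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove homogenization in every stationary ergodic environment of the plane for Hamiltonians whose sublevel sets may bend, provided that they always bend to the same side and hide no point from infinity. Star-shapedness is not needed. If both sides are allowed, homogenization can fail. The proof uses a criterion valid for all coercive planar Hamiltonians: homogenization can fail only if an effective sublevel or superlevel set is disconnected.
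\end{abstract}

\section*{Introduction}

Let $H(p,x,\omega)$ be a random Hamiltonian, coercive in $p$, with a stationary ergodic law. Let $u^\epsilon$ be the viscosity solution of
\begin{equation}\label{HJ}
\left\{\begin{array}{ll}
\partial_t u^\epsilon+H(Du^\epsilon,\frac{x}{\epsilon},\omega)=0 & \text{in }\R^n\times(0,+\infty),\\
u^\epsilon(\cdot,0)=u_{\rm in} & \text{in }\R^n.
\end{array}\right.
\end{equation}
The equation \emph{homogenizes} if there is a deterministic $\bar H$ such that, almost surely and for every bounded uniformly continuous $u_{\rm in}$, the functions $u^\epsilon$ converge locally uniformly to the solution of $\partial_tu+\bar H(Du)=0$ with the same datum. This holds when $H$ is convex in $p$ (Souganidis \cite{S99}, Rezakhanlou and Tarver \cite{RT00}), when it is level-set convex \cite{AS13,G19}, and when $n=1$ \cite{ATY16,G16}. Ziliotto \cite{Z17} showed that it can fail for $n=2$. Feldman and Souganidis \cite{FS17} then showed that any strict saddle point of the Hamiltonian produces a counterexample. For viscous counterexamples, see \cite{FFZ21,J26}.

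These examples raise the question of which nonconvex Hamiltonians homogenize in all environments. For $n\ge2$, the known positive results are of two kinds. Some decompose $H$ into quasiconvex and quasiconcave pieces \cite{ATY15,QTY18,G19}. The others restrict the law of the environment: they assume invariance by rotation \cite{CS17}, or a finite range of dependence together with homogeneity \cite{AC18}, star-shaped sublevel sets \cite{FS17} or oriented dynamics \cite{DSZ24}. Feldman and Souganidis explain that star-shapedness is the natural limit of methods based on half-space metric problems, and doubt that it is necessary for homogenization.

In this paper we take $n=2$ and assume only that the environment is stationary and ergodic. We prove homogenization for a class of Hamiltonians, called \emph{left-handed}, which goes beyond star-shapedness. It contains, for instance,
\begin{equation}\label{cubic}
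G(p)=(p_1+p_2^3)^2+p_2^2,
\end{equation}
whose large sublevel sets are not star-shaped about any point. The mirror class of right-handed Hamiltonians homogenizes as well. The union of the two classes does not: we give a counterexample in which $H(\cdot,x,\omega)$ is always left-handed or right-handed, and has a single critical point. Thus homogenization depends on a chirality of the Hamiltonian.

We also prove a converse to the saddle point mechanism of \cite{Z17,FS17}. For every coercive planar Hamiltonian, a failure of homogenization forces a disconnected level structure for the upper or the lower effective Hamiltonian.

Section \ref{sec:results} defines the class and states the results. Section \ref{sec:criterion} proves the general criterion, and Section \ref{sec:main} proves the main theorem. Section \ref{sec:mix} studies what happens when the two hands are mixed.

\section{One-handed Hamiltonians}\label{sec:results}

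\subsection{The setting}

Let $(\tau_y)_{y\in\R^2}$ be a measurable, measure-preserving and ergodic action on $(\Omega,\mathcal F,\mathbb P)$. Throughout the paper:
\begin{itemize}
\item $H(p,x+y,\omega)=H(p,x,\tau_y\omega)$;
\item for each $R$, $H$ is bounded and Lipschitz on $B_R\times\R^2$, uniformly in $\omega$;
\item $H(p,x,\omega)\to+\infty$ as $|p|\to\infty$, uniformly in $(x,\omega)$.
\end{itemize}
Identifying $\omega$ with $H(\cdot,\cdot,\omega)$, we may assume that $\Omega$ is a compact metric space. We usually omit $\omega$. A \emph{subsolution at level $\lambda$} is a Lipschitz viscosity solution of $H(Dw,x)\le\lambda$, and supersolutions are defined likewise (see \cite{CIL92}). We write $D^+w(x)$ for the set of supergradients of $w$ at $x$, and $q^\perp$ for the rotation of $q$ by $+\pi/2$.

For $\delta>0$, let $v_p^\delta$ be the bounded solution of
\[
\delta v_p^\delta+H(p+Dv_p^\delta,x)=0\quad\text{in }\R^2.
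\]
It is stationary and, for $p,q$ in a bounded set,
\begin{equation}\label{bounds}
|\delta v_p^\delta|+|Dv_p^\delta|\le C,\qquad |\delta v_p^\delta-\delta v_q^\delta|\le C|p-q|.
\end{equation}
By ergodicity, the \emph{upper and lower effective Hamiltonians}
\[
\Hp(p):=\limsup_{\delta\to0}\,-\delta v_p^\delta(0),\qquad \Hm(p):=\liminf_{\delta\to0}\,-\delta v_p^\delta(0)
\]
are deterministic, on one event of probability one for all $p$. They are locally Lipschitz, and lie between the infimum and the supremum of $H(p,\cdot,\cdot)$. It is standard that (\ref{HJ}) homogenizes if $\Hp=\Hm$, whatever the shape of $H$ (see \cite{AS13,ATY15,FS17}).

\subsection{The class}

A \emph{left arc} from $o$ to $q$ is a polygonal line $o=q_0,q_1,\dots,q_m=q$, with $m\ge2$, which lists the vertices of a convex polygon in counterclockwise order. It turns left, and it lies on the right of the oriented chord $[o,q]$.

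\begin{definition}
A continuous coercive function $G:\R^2\to\R$ is \emph{left-handed} if, for all $q\ne0$ and $\eta>0$:
\begin{itemize}
\item[(L1)] there is a left arc from $0$ to $q$ on which $G<G(q)+\eta$;
\item[(L2)] there is a half-line starting at $q$ on which $G\ge G(q)$.
\end{itemize}
It is \emph{right-handed} if $p\mapsto G(-p_1,p_2)$ is left-handed.
\end{definition}

By (L1), $G$ is minimal at $0$. If the sublevel sets of $G$ are star-shaped about $0$, then $G$ has both hands. Condition (L2) holds as soon as $G$ is quasiconvex in one fixed direction.

Let us check that (\ref{cubic}) is left-handed. It is convex in $p_1$. The curve
\[
\gamma(t)=\big(t(q_1+q_2^3)-t^3q_2^3,\ tq_2\big),\qquad 0\le t\le1,
\]
joins $0$ to $q$ and satisfies $G(\gamma(t))=t^2G(q)$ and $\det(\gamma',\gamma'')=6tq_2^4\ge0$. This gives (L1). For $L\ge2$, the set $\{G\le L^2\}$ is centrally symmetric, and contains $(-L^3,L)$ but not half of this vector. Hence it is not star-shaped about any point.

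\subsection{Main results}

\begin{theorem}\label{main}
Assume that, almost surely, $H(\cdot,x,\omega)$ is left-handed for all $x\in\R^2$. Then $\Hp=\Hm$, and (\ref{HJ}) homogenizes. The same holds with ``right-handed'' in place of ``left-handed''.
\end{theorem}

In particular, if $G$ is left-handed and locally Lipschitz, then $G(M(x,\omega)p)-V(x,\omega)$ homogenizes for every stationary ergodic pair $(M,V)$ with $\det M>0$ and $M$, $M^{-1}$, $V$ bounded and Lipschitz.

The next result makes no assumption on the shape of $H$.

\begin{theorem}\label{criterion}
Let $p\in\R^2$. For almost every $\lambda$ such that $\Hm(p)<\lambda<\Hp(p)$, at least one of the sets $\{\Hp<\lambda\}$ and $\{\Hm>\lambda\}$ is disconnected.
\end{theorem}

Finally, the hand has to be the same everywhere.

\begin{theorem}\label{mixed}
There is a Hamiltonian $H$ for which (\ref{HJ}) does not homogenize, although each $H(\cdot,x,\omega)$ is smooth, has $0$ as its only critical point, and is left-handed or right-handed.
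\end{theorem}

\section{Proof of the criterion}\label{sec:criterion}

\subsection{Preliminaries}

We use two standard consequences of the ergodic theorem.
\begin{itemize}
\item[(E1)] If $\mathbb P(E)>0$, then almost surely $\dist(x,\{y:\tau_y\omega\in E\})=o(|x|)$. Hence a stationary function with bounded gradient is $o(|x|)$, and its gradient has mean zero.
\item[(E2)] A function with a bounded stationary gradient is of the form $q\cdot x+o(|x|)$. We call $q$ its \emph{slope}. In the ergodic case, $q$ is the mean of the gradient.
\end{itemize}
Set $\check H(p,x):=-H(-p,x)$. A function $w$ is a supersolution for $H$ at level $\lambda$ if and only if $-w$ is a subsolution for $\check H$ at level $-\lambda$. The upper effective Hamiltonian of $\check H$ is $-\Hm(-p)$. The three lemmas of this section use coercivity only through (\ref{bounds}), so they also hold for $\check H$.

\begin{lemma}\label{compare}
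Let $\epsilon\in(0,1]$, $\rho>0$ and $\delta=1/(\rho\sqrt\epsilon)$. If $w$ is a subsolution at level $\lambda$ in $B_\rho$ and $w(x)\le w(0)+p\cdot x+\epsilon\rho$ there, then
\[
-\delta v_p^\delta(0)\le\lambda+C\sqrt\epsilon .
\]
If $w$ is a supersolution and $w(x)\ge w(0)+p\cdot x-\epsilon\rho$, then $-\delta v_p^\delta(0)\ge\lambda-C\sqrt\epsilon$. The constant $C$ depends only on $H$ and on a bound for $|p|$.
\end{lemma}

\begin{proof}
By (\ref{bounds}), for $C_1$ large the function
\[
w(x)-w(0)-p\cdot x-v_p^\delta(x)+v_p^\delta(0)-C_1\sqrt\epsilon\,|x|
\]
is negative on $\partial B_\rho$. It vanishes at $0$, so it has an interior maximum point $x$, at which $v_p^\delta(x)\le v_p^\delta(0)+\epsilon\rho$. Doubling the variables gives $-\delta v_p^\delta(x)\le\lambda+C\sqrt\epsilon$. Since $\delta\epsilon\rho=\sqrt\epsilon$, the first assertion follows. The second is symmetric.
\end{proof}

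\begin{lemma}\label{stationary}
If $\Hp(p)<\lambda$, there is a stationary function $z$, with a deterministic Lipschitz constant, such that $p\cdot x+z$ is a subsolution at level $\lambda$ in $\R^2$.
\end{lemma}

\begin{proof}
Take $\lambda'\in(\Hp(p),\lambda)$. Set $z_\delta:=v_p^\delta+\lambda'/\delta$, and let $M$ be a deterministic bound for $1+|\delta z_\delta|$. On the set $\{z_\delta>0\}$, we have $H(p+Dz_\delta,x)\le\lambda'$.

There are $c,\delta_0>0$ such that, with positive probability, $\delta z_\delta(0)\ge c$ for all $\delta\le\delta_0$. Fix $\eta>0$. By (E1) and (\ref{bounds}), there is almost surely an $N\ge M$ such that $z_\delta(x)>0$ whenever $M/\delta=N+\eta|x|$. Define
\[
w(x):=\max_{0<\delta\le1}\Big\{z_\delta(x)-\max\big(M/\delta,\ N+\eta|x|\big)\Big\}.
\]
Then $-N-\eta|x|<w(x)\le0$, so $z_\delta(x)>0$ for every optimal $\delta$. Hence $H(p+Dw,x)\le\lambda'+C\eta\le\lambda$ if $\eta$ is small. Moreover, $w$ has a deterministic Lipschitz constant $\Lambda$.

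Let $z$ be the supremum of all nonpositive $\Lambda$-Lipschitz solutions of $H(p+Dw,x)\le\lambda$. It has the required properties.
\end{proof}

\subsection{A mean value property}

The last step of the next proof, a local limit in law, comes from Cardaliaguet and Souganidis \cite{CS17}. We combine it with an inf-convolution at a random scale, which keeps the limiting slope near $p$.

\begin{lemma}\label{mean}
Let $\mathcal D$ be a closed disc centered at $p$, with $\max_{\mathcal D}\Hm<\Hp(p)$. Then $p$ belongs to the convex hull of $\{q\in\partial\mathcal D:\Hp(q)\ge\Hp(p)\}$.
\end{lemma}

\begin{proof}
We may assume that $p=0$. Let $r$ be the radius of $\mathcal D$. If the conclusion fails, there are a unit vector $e$, a number $\gamma\in(0,r)$ and a level $\lambda<\Hp(0)$ such that $\Hm<\lambda$ on $\mathcal D$, and $\Hp<\lambda$ on
\[
Z:=\{\xi:\ r-\gamma\le|\xi|\le r,\ \xi\cdot e\ge-\gamma\}.
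\]

\emph{Step 1: a random scale.} By Lemma \ref{compare} and (\ref{bounds}), there are $\epsilon,\rho_0>0$ and an event $E$ of positive probability with the following property. On $E$, for $\rho\ge\rho_0$ and $\xi\in Z$, no supersolution at level $\lambda$ in $B_\rho$ satisfies $w(x)\ge w(0)+\xi\cdot x-\epsilon\rho$ throughout $B_\rho$.

Set $\mathcal E:=\{y:\tau_y\omega\in E\}$, and let $\eta>0$ be a small constant. Let $\varrho$ be the smallest $\eta$-Lipschitz function above $2\rho_0/\eta+\dist(\cdot,\mathcal E)/\eta^2$. It is stationary, and finite by (E1).

\emph{Step 2: inf-convolution.} For an integer $j\ge1$, set
\[
w_j:=\min\Big(0,\ \min_{1/j\le\delta\le1}\big(v_0^\delta+\lambda/\delta\big)\Big).
\]
This function is stationary, bounded, and $\Lambda$-Lipschitz with $\Lambda$ independent of $j$. It is a supersolution at level $\lambda$ on $\{w_j<0\}$. Since $\Hp(0)>\lambda$, we have $w_j(0)\to-\infty$ almost surely. Define
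\[
\tilde w_j(x):=\min_y\Big\{w_j(y)+r\sqrt{|x-y|^2+\varrho(y)^2}\Big\}.
\]
This function is stationary and $r$-Lipschitz. Hence $\xi:=D\tilde w_j(0)$ exists almost surely, $|\xi|\le r$ and $\mathbb E\xi=0$. In particular
\begin{equation}\label{half}
\mathbb P(\xi\cdot e\ge-\gamma)\ge\gamma/(r+\gamma).
\end{equation}
Let $y$ be a minimizer for $x=0$. Then $\xi=-ry/\sqrt{|y|^2+\varrho(y)^2}$ and, for all $y'$,
\begin{align}
w_j(y')&\ge w_j(y)+\xi\cdot(y'-y)-r\eta|y'-y|-\frac{r|y'-y|^2}{2\varrho(y)},\label{touch}\\
w_j(y')&\ge w_j(y)-r(1+\eta)|y'-y|.\label{cone}
\end{align}

Assume that $w_j(0)+r\varrho(0)<0$, an event whose probability tends to one. Then $w_j(y)<-r\varrho(y)$. Set $\rho:=\eta\varrho(y)\ge2\rho_0$. If $\Lambda\eta\le r$, then $w_j$ is negative, hence a supersolution, in $B_\rho(y)$. There is a point $y_0\in\mathcal E$ with $|y_0-y|\le2\eta\rho$. By (\ref{touch}), for $\eta$ small,
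\[
w_j(y')\ge w_j(y_0)+\xi\cdot(y'-y_0)-\epsilon\rho/2\quad\text{in }B_{\rho/2}(y_0).
\]
By Step 1, $\xi\notin Z$.

Together with (\ref{half}), this shows that $|\xi|<r-\gamma$ with a probability bounded below as $j\to\infty$. On this event, $|y|\le C\varrho(y)\le C\varrho(0)+C\eta|y|$, where $C$ depends only on $r$ and $\gamma$. So $|y|\le2C\varrho(0)$ if $\eta$ is small. By (\ref{cone}), there is a constant $N$ such that the event
\begin{equation}\label{event}
w_j(y')-w_j(0)\ge-r(1+\eta)|y'|-N\quad\text{for all }y'
\end{equation}
has a probability bounded below as $j\to\infty$.

\emph{Step 3: the limit.} Along a subsequence, the law of $(\omega,w_j-w_j(0))$ converges to the law of a pair $(\omega,w)$. The first marginal is $\mathbb P$, the pair $(\omega,Dw)$ is stationary, and $w$ is almost surely a supersolution at level $\lambda$ in $\R^2$. By (E2), $w$ has a random slope $q$, and Lemma \ref{compare} gives $\Hm(q)\ge\lambda$. Condition (\ref{event}) is closed, so $|q|\le r(1+\eta)$ with positive probability. For $\eta$ small, this contradicts $\max_{\mathcal D}\Hm<\lambda$.
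\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

A continuous function has at most countably many local extremal values. By this fact and the coarea formula, almost every $\lambda\in(\Hm(p),\Hp(p))$ is not a local extremal value of $\Hp$ or $\Hm$, and is such that $\{\Hp=\lambda\}\cup\{\Hm=\lambda\}$ has finite length. Fix such a $\lambda$. Set $A:=\{\Hp<\lambda\}$ and $B:=\{\Hm>\lambda\}$. Let $U$ be the component of $\{\Hm<\lambda<\Hp\}$ that contains $p$. The open sets $A,B,U$ are disjoint, and $U$ is bounded.

Call $q$ a \emph{tip} if it is the unique farthest point of $\overline U$ from some point $o$. There are at least three tips. Indeed, given a line, taking $o$ far away on a suitable side gives a farthest point outside the line, and moving $o$ away from this point makes it the unique one.

We claim that $\Hm(q)=\Hp(q)=\lambda$ at each tip. Clearly $\Hm(q)\le\lambda\le\Hp(q)$. Suppose that $\Hm(q)<\lambda$, and let $\mathcal D_0$ be a closed disc centered at $q$ on which $\Hm<\lambda$. Choose $p_1\in U\cap\mathcal D_0$ farther from $o$ than all points of $\overline U\cap\partial\mathcal D_0$. The compact set
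\[
Z:=\overline U\cap\mathcal D_0\cap\{\Hp\ge\Hp(p_1)\}
\]
is contained in $U$. Let $p_2$ be a point of $Z$ farthest from $o$. A small disc centered at $p_2$ lies in $U\cap\mathcal D_0$. By Lemma \ref{mean}, $p_2$ is a convex combination of other points of $Z$, which is impossible. The case $\Hp(q)>\lambda$ is excluded in the same way, using $\check H$. By the choice of $\lambda$, each tip therefore lies in $\partial A\cap\partial B\cap\partial U$.

Suppose that $A$ and $B$ are connected. Let $O$ be one of $A,B,U$, and let $q$ be a tip. For almost every small $s$, the circle $\partial B_s(q)$ meets $\partial O$ in a finite set, so $O\cap B_s(q)$ has finitely many components. Along a sequence $s\to0$, choose nested components that have $q$ in their closure. This yields a path in $O$ converging to $q$. Thus each of $A,B,U$ contains a tripod whose legs end at three given tips. We obtain an embedding of the complete bipartite graph $K_{3,3}$ in the plane, a contradiction. \qed

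\section{Proof of the main theorem}\label{sec:main}

\subsection{Intuition of the result}

By Theorem \ref{criterion}, it is enough to connect each point of $\{\Hp<\lambda\}$ to $0$, and each point of $\{\Hm>\lambda\}$ to infinity. Let $u$ be a subsolution. If the sublevel sets of $H$ are star-shaped, then $\theta u$ is a subsolution for $0\le\theta\le1$, and there is nothing more to do. In general, the chord $[0,Du(x)]$ leaves the sublevel set and has to be replaced by a left arc. Points chosen on these arcs have no reason to form a gradient field.

We consider instead the convex set $C(x)$ enclosed by the arc and its chord, and solve the convex problem $Dw\in\partial C(x)$. This is a one-player control problem, so the subadditive ergodic theorem applies. The gradient of $w$ lies on the chord when the optimal path moves to the left along a level line of $u$. Such a move is free \emph{everywhere}, because all the arcs lie on the same side of their chords. It can therefore be postponed, and the chord is never needed. Hence $w$ is a subsolution of the original equation. The slopes obtained in this way describe a convex arc from $0$ to the slope of $u$.

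\subsection{Reduction}

By reflection, we may assume that $H$ is left-handed. Let $\lambda_0:=\sup_xH(0,x)$, which is almost surely constant. Since $H(\cdot,x)$ is minimal at $0$, we have $-\delta v_p^\delta(x)\ge H(0,x)$ for all $x$. Hence $\Hm\ge\lambda_0$ everywhere, and $\Hp(0)=\lambda_0$. Theorem \ref{main} thus follows from Theorem \ref{criterion} and the next proposition.

\begin{proposition}\label{connected}
For $\lambda>\lambda_0$, the sets $\{\Hp<\lambda\}$ and $\{\Hm>\lambda\}$ are connected.
\end{proposition}

We treat the two sets together.
\begin{description}
\item[Case 1.] $F:=H$, $\lambda^*:=\lambda$ and $\kappa:=0$.
\item[Case 2.] $F:=\check H$, $\lambda^*:=-\lambda$, and $\kappa$ is an arbitrarily large number.
\end{description}
Let $\bar F^+$ be the upper effective Hamiltonian of $F$, and let $d_0\ne0$ satisfy $\bar F^+(d_0)<\lambda^*$. We shall find $d$ arbitrarily close to $d_0$ and a connected subset of $\{\bar F^+<\lambda^*\}$ containing $d$ and $\kappa d$. In Case 2, this open set contains the exterior of a disc and does not contain $0$. So the proposition will follow in both cases.

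Fix $\mu$ and $\eta>0$ with $\bar F^+(d_0)<\mu<\mu+4\eta<\lambda^*$. There are $0<r_0<R$ such that:
\begin{itemize}
\item in Case 1, $F>\lambda^*$ outside $B_R$;
\item in Case 2, $F\le\mu$ outside $B_R$ and $F>\lambda^*$ in $B_{r_0}$.
\end{itemize}
In Case 2, note that $-F(\cdot,x)$ is left-handed, since the definition is invariant under rotation by $\pi$.

\subsection{A piecewise affine subsolution}

By Lemma \ref{stationary}, there is a subsolution $\hat u$ for $F$ at level $\mu$ such that $\hat u-d_0\cdot x$ is stationary. For $N$ large, $h$ small and $\zeta\in\R^2$ small, set
\[
u(x):=\max_{y\in h\Z^2}\Big\{\hat u(y)-\frac N2|x-y|^2\Big\}+\frac N2\dist(x,h\Z^2)^2+\zeta\cdot x .
\]
This function has slope $d:=d_0+\zeta\neq0$. It is a difference $\phi_1-\phi_2$ of convex piecewise affine functions, where $\phi_2(x)=N\max_{y\in h\Z^2}(x\cdot y-|y|^2/2)$. Its gradient takes values in a deterministic finite subset of $\zeta+Nh\Z^2$. We make three generic choices.
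\begin{itemize}
\item The action of $2h\Z^2$ is ergodic. This excludes only countably many $h$, because $(\tau_y)$ has countably many eigenvalues.
\item No line through two points of $\zeta+Nh\Z^2$ contains $0$.
\item We color as a checkerboard a translate of the square grid of side $h$. By Fubini's theorem, we may choose the translate so that, almost surely, none of its lines contains a kink segment of $\phi_1$ or $\phi_2$.
\end{itemize}
From now on, stationarity refers to $2h\Z^2$. The squares and the domains where $\phi_1,\phi_2$ are affine cut the plane into a locally finite family of convex \emph{cells}. Let $p_T\neq0$ be the gradient of $u$ in the cell $T$. The normals to the edges belong to a deterministic finite set of lattice directions. By the choice of $\zeta$, $u$ is nonconstant on every edge.

If $N$ is large and then $h,\zeta$ are small, we have
\begin{equation}\label{slack}
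F(p,x)\le\mu+\eta\qquad\text{whenever }x\in T\text{ and }|p-p_T|\le2Nh.
\end{equation}
Indeed, a maximizer $y$ in the definition of $u(x)$ is within $O(h+1/N)$ of $x$. It maximizes $\hat u-\frac N2|x-\cdot|^2$ over $\R^2$ up to an error $O(h)$. Subtracting $|\cdot-y|^2$ produces a true maximum point within $O(\sqrt h)$ of $y$. At that point $\hat u$ has a supergradient $N(y-x)+O(N\sqrt h)$, while $p_T=N(y-x)+\zeta+O(Nh)$.

The sets $\partial\phi_2(x)$ have diameter less than $2Nh$. So every supergradient of $u$ at a point of $T$ is within $2Nh$ of $p_T$. Hence $u$ is a subsolution at level $\mu+\eta$. So is $\kappa u$: in Case 1 because $F(\cdot,x)$ is minimal at $0$, and in Case 2 because these supergradients have norm at least $r_0$ and $\kappa$ is large.

Let $T$ lie in a square with center $x_T$. Set $\mu_T:=\mu+2\eta$ if the square is white, $\mu_T:=\mu+3\eta$ if it is black, and
\[
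K_T:=\{p: F(p,x_T)\le\mu_T\}.
\]
For $h$ small, $F(p_T,x_T)<\mu_T$, and
\begin{equation}\label{inK}
F(p,x)\le\mu+4\eta\qquad\text{for }p\in K_T,\ x\in T.
\end{equation}
Let $T^-,T^+$ be two cells with a common edge, and let $e$ be its unit normal pointing into $T^+$. We write $p^\pm,K^\pm$ for the corresponding objects. For $h$ small, one of the following holds:
\begin{itemize}
\item[(a)] the cells lie in different squares, $p^+=p^-$, and one of $K^\pm$ contains the other;
\item[(b)] the cells lie in the same square, $K^+=K^-$, and either $p^+-p^-$ is a positive multiple of $e$ or $[p^+,p^-]\subset K^+$.
\end{itemize}
For (b), use (\ref{slack}): a jump of the other sign comes from $\phi_2$ and has size at most $Nh$.

\subsection{Convex sets attached to the cells}

We attach to each cell a compact convex set $C_T$ which lies on the right of the oriented \emph{chord} $[\kappa p_T,p_T]$ and meets its line exactly along the chord. The \emph{arc} of such a set is its boundary minus the open chord if the set has interior, and is the chord itself otherwise. The arc $\Gamma_T$ of $C_T$ will lie in $K_T$.

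\emph{Case 1.} Consider all such convex sets with chord $[0,p_T]$ whose arc lies in $K_T$. By (L1), this family contains a polygon. It is stable under finite intersections and decreasing limits. Let $C_T$ be its smallest element. If a line meets the interior of $C_T$ but not the chord, then its intersection with $C_T$ is not contained in $K_T$. Otherwise we could cut off a cap.

\emph{Case 2.} Let $O:=\{F(\cdot,x_T)<\mu_T\}$. There is a half-line $\rho_T=p_T+\R_+\nu_T\subset O$, with $|\nu_T|=1$, that has $0$ strictly on its left. To see this, start from a half-line given by (L2). Suppose that it has $0$ strictly on its right. Then it meets every left arc from $0$ to $sp_T$ with $s>1$, so $sp_T\in O$ by (L1). Thus, if the half-line does not already suit, the outward radial half-line lies in $O$. We may tilt the latter slightly to the left, because $\R^2\setminus O$ is compact. We take for $\nu_T$ the first suitable direction in a fixed dense sequence.

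Let $C_T$ be the triangle with vertices $\kappa p_T$, $p_T+\kappa\nu_T$ and $p_T$. Since $\rho_T$ avoids $B_{r_0}$, the counterclockwise angle from $p_T$ to $\nu_T$ lies in $(0,\pi-\theta_0)$ for a deterministic $\theta_0>0$. Hence the \emph{far side} $[\kappa p_T,p_T+\kappa\nu_T]$ is at distance at least $c\kappa$ from $0$. For $\kappa$ large, $\Gamma_T\subset K_T$.

In both cases the sets $C_T$ are stationary and uniformly bounded. Each is contained in a convex polygon that has the chord as a side. The following lemma controls what happens across an edge.

\begin{lemma}\label{refraction}
Let $T^\pm$ and $e$ be as above. Let $\ell$ be a line with direction $e$, ordered by $e$, and set $I^\pm:=C^\pm\cap\ell$. Assume that $b:=\max I^+$ belongs to $\Gamma^+$, that $a\in I^-\cap\Gamma^-$, and that $b<\xi<a$. Then $\xi\in K^+\cup K^-$.
\end{lemma}

\begin{proof}
The set $K:=K^+\cup K^-$ is one of $K^\pm$. Suppose that $\xi\notin K$. Rotate the plane so that $e$ points east. The points $p^\pm$ have a common height $k$, and $k\ne0$ because $u$ is nonconstant on the edge. Either $p^-$ is strictly west of $p^+$, or $[p^+,p^-]\subset K$.

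\medskip
\emph{Case 1.} By (L2), there is a half-line $\rho$ from $\xi$ that avoids $K$. It can cross $\partial C^\pm$ only through the open chord, hence at most once. So it misses each of the sets $C^\pm$ that does not contain $\xi$. In particular it misses $C^+$. Let $\Delta$ be the triangle with vertices $0,p^+,p^-$.

Assume first that $\xi\in C^-$. Then $C^-$ has interior and $a=\max I^-$. The half-line leaves $C^-$ at a point $z$ of the open chord. The set $C^+$ meets every horizontal line between $\xi$ and $z$, and $\xi$ is east of $C^+$. Hence $z$ is east of $C^+$. It follows that $p^-$ is east of $p^+$, so $[p^+,p^-]\subset K$. Thus $\rho$ meets $\partial\Delta$ only at $z$.

If $k>0$, then $\rho$ enters $\Delta$ at $z$ and can never leave, which is absurd. If $k<0$, then $\rho$ leaves $\Delta$ at $z$. So $\xi\in\Delta$, and $\ell$ crosses the open chord of $C^-$. Since $C^-$ lies west of its chord, the crossing point is $\max I^-=a$. This contradicts $a\in\Gamma^-$.

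Assume now that $\xi\notin C^-$, so that $\xi$ lies between $I^+$ and $I^-$. If $\ell$ meets the chords, then $\xi\in\Delta$ and $p^-$ is east of $p^+$. In this case $\rho$ misses all three sides of $\Delta$, which is absurd.

So $\ell$ misses the chords. The sets $C^\pm$ are not nested, whereas in (a) they are nested by minimality. Thus (b) holds and $K=K^-$. Moving $\ell$ slightly towards the chords, we may assume that it meets the interior of $C^-$, with $I^+$ still strictly west of $I^-$. By minimality, $I^-$ contains a point outside $K$. Both ends of $I^\pm$ lie on the arcs, so this is the situation that we have just excluded.

\medskip
\emph{Case 2.} Let $y$ be the height of $\xi$, so that $|y|<R$. The ratio $|k|/|p^\pm|$ has a positive lower bound independent of $\kappa$. So we may assume that $\kappa|k|>R$.

If $k>0$, the chord is the east side of $C^+$ at heights in $(k,\kappa k)$. Hence $y\le k$. If $y=k$, then $b=p^+$ and $\max I^-=p^-$, so $\xi\in[p^+,p^-]\subset K$, a contradiction. Thus $y<k$, both $\nu^\pm$ point downwards, and $b\in\rho^+$.

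If $k<0$, the polar angles of the points of the far side of $C^+$ stay away from $\pm\pi$. For $\kappa$ large, this side can therefore meet $\ell$ only east of $B_R$. So $b$ is not on it. This forces $\nu^+$ to point downwards, $y\le k$ and $b\in\rho^+$.

Suppose that $\nu^-$ also points downwards. The set $C^-$ lies west of the line of $\rho^-$. So $\xi$ is strictly east of $\rho^+$ and strictly west of $\rho^-$. The two half-lines either cross above $\ell$, or are joined by $[p^+,p^-]\subset K$. Thus $\xi$ lies in a region whose boundary is in $K$, and which is west of the line of $\rho^-$. But $0$ is east of this line, and by (L1) it is joined to $\xi$ outside $K$. This is a contradiction.

In the remaining case, $k<0$, and $\nu^-$ points upwards or due east. By (L1), there is a left arc from $0$ to $\xi$ that avoids $K$. It starts above the height $k$ and has to avoid $\rho^-$. So it first reaches this height west of $p^-$, hence also west of $p^+$. To get to $\xi$, it must pass around $\rho^+$. It therefore goes strictly above the height $k$ again, and then ends at the height $y\le k$. This is impossible, since an open half-plane meets the boundary of a convex polygon in a connected set.
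\end{proof}

\subsection{Removing the critical points}

The function $f:=(1-\kappa)u$ has slope $\bar d:=(1-\kappa)d\ne0$. We cut its hills and fill its pits. For $t\in\R$, let $U_t$ be the component of $\{f>t\}$ that contains $s\bar d$ for all large $s$. Set
\[
f^*(x):=\sup\{t:x\in U_t\}.
\]
Then $\{f^*>t\}=U_t$ and $\inf_{s\ge0}f(x+s\bar d)\le f^*(x)\le f(x)$, so $f^*$ has slope $\bar d$. Next, let $V_t$ be the component of $\{f^*<t\}$ that contains $-s\bar d$ for all large $s$. Set
\[
g(x):=\inf\{t:x\in V_t\}.
\]
Then $g\ge f^*$, and $g$ has a stationary gradient and slope $\bar d$.

The set $\{g<t\}=V_t$ is connected. So is $\{g>t\}$. Indeed, it contains $U_t$. Any other point $x$ of it lies, for $t<t'<g(x)$, in a component of $\{f^*<t'\}$ on which $g\ge t'$, and the boundary of this component is in $U_t$.

The sublevel and superlevel sets of $f$ and $f^*$ in a cell $T$ are convex. Hence, for some constants $c_T,c_T'$,
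\[
f^*=\min(f,c_T),\qquad g=\max(f^*,c'_T)\qquad\text{in }T.
\]
Each cell thus splits into at most three convex \emph{pieces}. At most one is \emph{active}, and there $g=f^*=f$. The others are \emph{flat}, and there $g$ is constant. Define
\[
u_0:=u-f^*,\qquad u_1:=u_0+g.
\]
On active pieces, $u_0=\kappa u$ and $u_1=u$. Both functions are subsolutions at level $\mu+\eta$. Indeed, $u_0\ge\kappa u$, and $u_0-u$ is locally constant where the inequality is strict. Likewise $u_1\ge u$, and $u_1-u_0$ is locally constant where the inequality is strict.

Call $t$ \emph{regular} if it is not the value of $g$ at a vertex of a piece. For such $t$, the set $\{g=t\}$ is a properly embedded one-dimensional manifold. Its complement has exactly two components, both unbounded, so it is a single infinite curve. We orient it by $Dg^\perp$, and call this direction \emph{forward}. Since $g$ has slope $\bar d$, the curve comes from infinity in the direction $-\bar d^\perp$ and goes to infinity in the direction $\bar d^\perp$.

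\subsection{A convex problem}

Set $C'(x):=C_T-\kappa p_T$ in the active piece of $T$, and $C'(x):=\{0\}$ in flat pieces. In an active piece, $C'$ lies on the right of its chord $[0,Dg]$. A Lipschitz function $W$ is \emph{admissible} if $DW(x)\in C'(x)$ almost everywhere. The functions $0$ and $g$ are admissible, and finite-valued infima and suprema of admissible functions are admissible. Since $DW\cdot Dg^\perp\le0$,
\begin{equation}\label{monotone}
\text{admissible functions are nonincreasing in the forward direction.}
\end{equation}
Define
\[
m(x,y):=\sup\{W(y)-W(x):W\text{ admissible}\}.
\]
This function is stationary, satisfies the triangle inequality, and obeys $0\le m(x,y)\le C|x-y|$. As in the convex theory \cite{S99,RT00,DS11}, the subadditive ergodic theorem shows that, almost surely and locally uniformly,
\begin{equation}\label{shape}
\frac1L\,m(Lx,Ly)\longrightarrow\sigma(y-x)\qquad\text{as }L\to\infty.
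\end{equation}
Here $\sigma$ is the support function of a deterministic compact convex set $\bar C$, which contains $0$ and $\bar d$.

\begin{lemma}\label{face}
If $q\in\bar C$, then $q\cdot\bar d^\perp\le0$. Equality holds only if $q\in[0,\bar d]$.
\end{lemma}

\begin{proof}
For $\epsilon>0$, set $W_\epsilon(x):=\inf_y\{q\cdot y+m(y,x)+\epsilon|x-y|\}$, which is finite by (\ref{shape}). The function $W_\epsilon-q\cdot x$ is stationary, and $DW_\epsilon\in C'+\overline B_\epsilon$ almost everywhere. A weak-$*$ limit of these gradients is the gradient of an admissible function $W$. It is stationary, with mean $q$. The mean of the Jacobian $DW\cdot Dg^\perp$ is $q\cdot\bar d^\perp$, which is therefore nonpositive.

If it is zero, then $DW\in[0,Dg]$ almost everywhere. So $W$ is constant on each flat piece and on each regular level curve. Hence $W=\Theta\circ g$ with $0\le\Theta'\le1$, and $q\in[0,\bar d]$.
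\end{proof}

Let $\Sigma$ be the set of points of $\bar C$ that admit a unit outer normal different from $\bar d^\perp/|\bar d|$. By Lemma \ref{face}, its closure is either $[0,\bar d]$ or $\partial\bar C$ minus the open segment $(0,\bar d)$. It is connected and contains $0$ and $\bar d$. Since $\kappa d+\bar d=d$, Proposition \ref{connected} follows from
\begin{equation}\label{goal}
\bar F^+(\kappa d+q)\le\mu+4\eta\qquad\text{for all }q\in\Sigma.
\end{equation}

Fix $q\in\Sigma$ and such a normal $n$. For $M\ge2$, let $S:=\{Mn+sn^\perp:|s|\le1\}$. For large $L$, we choose a finite set $Y_L$ of points on regular levels, such that $Y_L/L$ converges to $S$ in the Hausdorff distance, and
\begin{equation}\label{sources}
\text{no point of $Y_L$ is reached from $B_L$ by moving forward along a level curve.}
\end{equation}
If $n\cdot\bar d\ne0$, it is enough to take $M$ large, for then the values of $g$ on $Y_L$ and on $B_L$ are different. Otherwise $n=-\bar d^\perp/|\bar d|$. In this case, take a finite set of regular levels that is $o(L)$-dense in $[-L|\bar d|,L|\bar d|]$, and select on each level curve its first point on the line $\{x\cdot n=ML\}$. The part of the curve before this point misses $B_L$, which gives (\ref{sources}).

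Define
\[
W(x):=\max_{y\in Y_L}\{q\cdot y-m(x,y)\},\qquad w:=u_0+W.
\]
The function $W$ is the smallest admissible function such that $W(y)\ge q\cdot y$ on $Y_L$. For $|x|\le1$, the half-line $x+\R_+n$ meets $S$, and $\sigma(n)=q\cdot n$. So (\ref{shape}) gives $W(Lx)/L\to q\cdot x$, uniformly in $B_1$. Moreover, $u_0$ has slope $\kappa d$. By Lemma \ref{compare}, (\ref{goal}) follows once we prove that $w$ is a subsolution for $F$ at level $\mu+4\eta$ in $B_L$.

\subsection{The subsolution property}

Let $x_0\in B_L$ and $\xi\in D^+w(x_0)$. We show that $F(\xi,x_0)\le\mu+4\eta$, according to the position of $x_0$.

\medskip
\emph{1. The point $x_0$ is inside the active piece of a cell $T$.} We prove that $\xi\in\Gamma_T$, which is enough by (\ref{inK}). We have $\xi\in C_T$, since $Dw\in C_T$ almost everywhere near $x_0$. If $\xi$ were interior to $C_T$, we could replace $w$ near $x_0$ by its minimum with
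\[
w(x_0)+\xi\cdot(x-x_0)+\epsilon|x-x_0|-\epsilon',\qquad 0<\epsilon'\ll\epsilon\ll1,
\]
against the minimality of $W$.

It remains to exclude the open chord when $C_T$ has interior. Suppose that $\theta Dg\in D^+W(x_0)$ with $0<\theta<1$. Normalize so that $g(x_0)=W(x_0)=0$. Near $x_0$, use the coordinates $g$ and $s:=-Dg^\perp\cdot(x-x_0)$. For small $r>0$, consider the rectangle $\mathcal R:=\{0\le s<r,\ |g|<r\}$ and its side $J:=\{s=0,\ |g|\le r\}$.

Extend $J$ to a proper simple curve by two paths going to infinity, one in $\{g>r\}$ and one in $\{g<-r\}$. This curve separates the plane. Let $\mathcal S$ be the part of $\{|g|<r\}$ on the side that does not contain the interior of $\mathcal R$. A regular level curve with $|g|<r$ crosses the separating curve exactly once, on $J$. Its forward half is its intersection with $\mathcal S$. By (\ref{sources}), $\mathcal S$ contains no point of $Y_L$.

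We have $W\le\theta g+o(r)$ in $\mathcal R$. By (\ref{monotone}), the same bound holds on the regular levels of $\mathcal S$. It extends to all of $\mathcal S$ by continuity, and because $W$ and $g$ are constant on flat pieces. Define
\[
\Psi:=\theta g+\epsilon|g|+\epsilon s-\epsilon r/2\ \text{ in }\mathcal R,\qquad \Psi:=\theta g+\epsilon|g|-\epsilon r/2\ \text{ in }\mathcal S.
\]
For $\epsilon$ small, independently of $r$, we have $D\Psi\in C'$ almost everywhere. Indeed, $D\Psi\in[0,Dg]$ in $\mathcal S$, and in $\mathcal R$ the set $C'$ contains a half-disc centered at $\theta Dg$. For $r$ small, $\Psi\geq W+\epsilon r/4$ on the boundary of $\mathcal R\cup\mathcal S$. Replacing $W$ by $\min(W,\Psi)$ in this set gives an admissible function, unchanged on $Y_L$ and smaller at $x_0$. This contradicts minimality.

\medskip
\emph{2. The point $x_0$ is inside a flat piece, or inside an edge of a flat piece.} If $g$ is constant near $x_0$, then so is $w-u_0$, and we are done. Otherwise, $x_0$ is on an edge between a flat piece and an active one, and $W$ and $g$ are constant on this edge.

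Suppose that $g>g(x_0)$ on the active side. The set $C'$ is contained in a polygon with side $[0,Dg]$. So there is a vector $v$ with $Dg\cdot v<0$ and $C'\subset\{p\cdot v\le0\}$. The function $W$ is nonincreasing in the direction $v$, which leads to the edge. Hence $w-u_0$ has a local minimum at $x_0$, and $\xi\in D^+u_0(x_0)$. If $g<g(x_0)$ on the active side, the same argument at the vertex $Dg$ shows that $w-u_1$ has a local minimum at $x_0$. In both cases $F(\xi,x_0)\le\mu+\eta$.

\medskip
\emph{3. The point $x_0$ is inside an edge between two active pieces.} These pieces belong to two cells $T^\pm$. Let $e$ be as above and $\ell:=\xi+\R e$. Suppose that $\xi\notin K^+\cup K^-$.

We use the critical slopes of Imbert and Monneau \cite{IM17}. Let $b$ be the smallest point of $\ell$ that is a supergradient at $x_0$ of the restriction of $w$ to $T^+$. Let $a$ be the largest point of $\ell$ that is a supergradient at $x_0$ of the restriction of $w$ to $T^-$. Then $b\le\xi\le a$.

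We claim that $b\in\Gamma^+$. Let $\varphi$ be a $C^1$ function touching $w$ strictly from above at $x_0$ in $T^+$, with $D\varphi(x_0)=b$. By the minimality of $b$, for $\epsilon>0$ the function $w-\varphi+\epsilon e\cdot(x-x_0)$ has a positive maximum on a small closed half-disc. As $\epsilon\to0$, this maximum is attained at interior points that converge to $x_0$. So $b\in\Gamma^+$ by part 1. In the same way $a\in\Gamma^-$. Thus $b<\xi<a$.

Suppose that $\ell$ contains both an interior point $b'\ge b$ of $C^+$ and an interior point $a'\le a$ of $C^-$. Let $\psi$ be the continuous function with gradient $b'$ in $T^+$ and $a'$ in $T^-$, with $\psi(x_0)=w(x_0)$. Then $w\le\psi+o(|x-x_0|)$. Replacing $w$ near $x_0$ by its minimum with $\psi+\epsilon|x-x_0|-\epsilon'$ contradicts the minimality of $W$.

Exchanging the two cells and reversing $e$ if necessary, we may thus assume that $\ell$ contains no interior point $b'\ge b$ of $C^+$. Then either $b=\max(C^+\cap\ell)$, or $\ell$ misses the interior of $C^+$. In the latter case $C^+\cap\ell\subset\Gamma^+$, because $\ell$ is not parallel to the chord. In both cases $\max(C^+\cap\ell)$ belongs to $\Gamma^+$ and is smaller than $\xi$. This contradicts Lemma \ref{refraction}. So $\xi\in K^+\cup K^-$, and (\ref{inK}) applies.

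\medskip
\emph{4. The point $x_0$ is a vertex.} We may assume that $g$ is not constant near $x_0$. The function $g$ has no strict local extremum, because its strict sublevel and superlevel sets are connected. So a sector at $x_0$ on which $g-g(x_0)$ has a strict sign is bounded by two level segments, and on one of them the forward direction points to $x_0$. On this segment $u_0$ is constant and, by (\ref{monotone}), $W\ge W(x_0)$. Hence $0$ is not an interior point of the compact set $D^+w(x_0)$.

Suppose that $F(\xi,x_0)>\mu+4\eta$. There is a path in $\{F(\cdot,x_0)>\mu+4\eta\}$ from $\xi$ to infinity in Case 1, by (L2), and from $\xi$ to $0$ in Case 2, by (L1). It contains a boundary point $\xi'$ of $D^+w(x_0)$. Let $\varphi$ touch $w$ strictly from above at $x_0$, with $D\varphi(x_0)=\xi'$, and let $\xi_j\to\xi'$ with $\xi_j\notin D^+w(x_0)$. The functions $w-\varphi-(\xi_j-\xi')\cdot x$ have local maxima at points $x_j\to x_0$, with $x_j\ne x_0$. These points are not vertices when $j$ is large. Parts 1 to 3 then give $F(\xi',x_0)\le\mu+4\eta$, a contradiction.

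\medskip
This proves (\ref{goal}), Proposition \ref{connected} and Theorem \ref{main}. \qed

\section{Mixing the two hands}\label{sec:mix}

We now prove Theorem \ref{mixed}. A fast alternation of left and right bends creates an S-shaped valley, and a motion of this valley disconnects an effective sublevel set. The idea of producing the obstruction on a small periodic scale also appears in Jin \cite{J26}, for viscous equations.

We use the random weight $c_\omega:\R^2\to[1,2]$ of \cite[Sections 1.1, 2.3 and 2.4]{Z17}. It is $1$-Lipschitz, $\Z^2$-stationary and ergodic. For every small $\epsilon>0$, each of the following events has positive probability.
\begin{itemize}
\item For arbitrarily large $\rho$, $c_\omega=1$ on a horizontal segment of length $10\rho$ centered at an integer point of $\overline B_{\epsilon\rho}$.
\item For arbitrarily large $\rho$, $c_\omega=2$ on a vertical segment of length $10\rho$ centered at an integer point of $\overline B_{\epsilon\rho}$.
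\end{itemize}

\subsection{An S-shaped valley}

Let $\Phi(t,y)$ be smooth, $1$-periodic in $y$, equal to $t$ for $t\notin[1,5]$, and such that
\begin{align*}
\Phi(t,-\tfrac14)&<3\quad\text{for }t\le4, & \Phi(4,y)&<3\quad\text{for }-\tfrac14\le y\le0,\\
\Phi(t,\tfrac14)&>3\quad\text{for }t\ge2, & \Phi(2,y)&>3\quad\text{for }0\le y\le\tfrac14.
\end{align*}
With constants $L,M$ to be chosen, set
\[
H_0(p,x,\omega):=L^2\big(p_1-\Phi(p_1+p_2,x_2)\big)^2+(p_1+p_2)^2-M\big(c_\omega(x)-\tfrac32\big)_+ .
\]

For $t^*>5$, choose a function $t(y)$, smooth for $y\ne0$, as follows. It equals $4$ on $[-\frac14,0)$ and $2$ on $(0,\frac14]$. It passes monotonically from $-t^*$ to $4$ in a short interval to the left of $-\frac14$, and from $2$ to $t^*$ in a short interval to the right of $\frac14$. Farther out, it is constant. Then $|3-\Phi(t(y),y)|\ge\gamma$ for some $\gamma>0$ independent of $t^*$. Choose, in this order:
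\begin{itemize}
\item $L$ such that $L\gamma>10$;
\item $M$ such that $H_0((s,0),x)\le36$ whenever $0\le s\le6$ and $c_\omega(x)\ge7/4$;
\item $t^*$ such that $(t^*)^2\ge100+M$.
\end{itemize}

Consider a horizontal segment as above, with center $X$. Let $\psi'(y)=t(y)-3$ and $\psi(0)=0$. Set
\[
w^+(x):=3x_1+\psi(x_2-X_2).
\]
We have $H_0(Dw^+,x)\ge100$ in $B_\rho$ off the segment. Indeed, the potential vanishes where $|x_2-X_2|\le\frac12$, and $|t|=t^*$ elsewhere. Near the segment, $w^+$ is the minimum of two affine functions, both of which satisfy this inequality there. Note that $\psi$ is Lipschitz and bounded below.

Consider now a vertical segment, with center $X$. Let $\Theta$ be smooth and concave, with $\Theta'=6$ on $(-\infty,-\frac14]$ and $\Theta'=0$ on $[\frac14,\infty)$. Then $w^-(x):=\Theta(x_1-X_1)$ satisfies $H_0(Dw^-,x)\le36$ in $B_\rho$. In the respective balls,
\begin{equation}\label{barriers}
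w^+(x)-w^+(0)\ge3x_1-C(1+\epsilon\rho),\qquad w^-(x)-w^-(0)\le3x_1+C(1+\epsilon\rho).
\end{equation}

\subsection{Splitting the valley into one-handed ones}

Let $\beta$ be smooth, convex and Lipschitz, with $\beta=0$ on $(-\infty,0]$ and $\beta''\ge2\|\partial_t^2\Phi\|_\infty$ on $[1,5]$. For an integer $j$, set $\theta:=2\pi j(x_1-x_2)$ and
\[
\Phi_j(t,x):=t+2\sin^2\theta\,\big(\Phi(t,x_2)-t\big)+\sin\theta\,\beta(t).
\]
Let $H$ be obtained from $H_0$ by replacing $\Phi$ with $\Phi_j$. A uniform random translation makes it $\R^2$-stationary and ergodic. For each $x$, the function $\Phi_j(\cdot,x)$ is linear on $(-\infty,0]$, and it is convex or concave according to the sign of $\sin\theta$. The argument used for (\ref{cubic}), in the coordinates $(p_1,p_1+p_2)$, shows that $H(\cdot,x,\omega)$ is left-handed or right-handed. Its only critical point is $0$.

The average of $\Phi_j$ over $\theta$ is $\Phi$. So there is a smooth function $\chi(t,x_2,\theta)$, periodic in $\theta$, with $2\pi\,\partial_\theta\chi=\Phi_j-\Phi$. If $w$ has bounded first and second derivatives, set
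\[
w_j:=w+\frac1j\,\chi\big(\partial_1w+\partial_2w,\,x_2,\,\theta\big).
\]
Then $Dw_j=Dw+(\Phi_j-\Phi)(1,-1)+O(1/j)$, so $H(Dw_j,x)=H_0(Dw,x)+O(1/j)$. We apply this to $w^-$, and to each smooth sheet of $w^+$, taking the minimum of the two corrected sheets near the segment. For $j$ large, independently of $\rho$, we obtain a subsolution at level $37$ and a supersolution at level $99$. They still satisfy (\ref{barriers}).

Let $u$ solve $\partial_tu+H(Du,x)=0$ with initial datum $3x_1$. By finite speed of propagation, these barriers can be compared with $u$ at the origin at time $c\rho$, for some fixed $c>0$. The upper and lower limits of $u(0,T)/T$ are almost surely constant. Letting $\epsilon\to0$, we get almost surely
\[
\liminf_{T\to\infty}\frac{u(0,T)}{T}\le-99<-37\le\limsup_{T\to\infty}\frac{u(0,T)}{T}.
\]
By finite speed of propagation again, the datum may be truncated to a bounded one. This proves Theorem \ref{mixed}. \qed

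\medskip
We have not proved that handedness is necessary for a single Hamiltonian, and we close with this question. Let $G$ be a coercive Morse function on $\R^2$, minimal at $0$, such that $G(M(x,\omega)p)-V(x,\omega)$ homogenizes for all $(M,V)$ as in Section \ref{sec:results}. Must $G$ be left-handed or right-handed?

\end{document}
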